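\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\PSL}{\operatorname{PSL}_2}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}

\title[Joinings on surfaces of divergence type]{Joining measures for horocycle flows on surfaces of divergence type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the joinings of the horocycle flow on every hyperbolic surface of infinite area whose geodesic flow is ergodic: each ergodic joining with the horocycle flow of another surface comes from a common finite cover. Nothing is assumed about the topology, the injectivity radius or the rate of recurrence. In infinite genus this was known for $\mathbb Z$- and $\mathbb Z^2$-covers of compact surfaces. We also show that the hypothesis is necessary. Thus an ergodic horocycle flow determines its surface if and only if the geodesic flow is ergodic.
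\end{abstract}

\maketitle

\section{Introduction}

Ratner showed that horocycle flows on hyperbolic surfaces of finite area are measurably rigid: their isomorphisms, factors and joinings are all algebraic \cite{Ra1,Ra2,Ra3}. Two families of surfaces of infinite area were later found to behave in the same way. Flaminio--Spatzier \cite{FS} and Mohammadi--Oh \cite{MO} treated geometrically finite surfaces with their Burger--Roblin measures (see also \cite{Wa}). Pan \cite{Pan} treated $\mathbb Z$- and $\mathbb Z^2$-covers of compact surfaces with their Haar measures.

Pan uses the covering structure to control the return times of horocycles, and the bound on the rank to make the geodesic flow ergodic. We show that the first assumption can be dropped altogether and that the second cannot. This determines all surfaces whose horocycle flow is ergodic and rigid for the Haar measure.

Let $G=\PSL(\R)$ and put
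\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
u_t^+=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.
\]
These form subgroups $U$, $U^+$ and $A$, which act on the right. Unless stated otherwise, discrete subgroups are torsion-free and non-elementary. For two such groups write $X_i=\Gamma_i\backslash G$ and $Z=X_1\times X_2$, and let $\Delta$ be the diagonal embedding of $G$ in $G\times G$. The next two definitions are those of \cite{Pan}.

\begin{defn}
A \emph{$U$-joining} is a $\Delta(U)$-invariant measure on $Z$ whose projections to $X_1$ and $X_2$ are Haar measures. In particular, both projections are locally finite.
\end{defn}

\begin{defn}
Let $g_0\in G$ and $\tau\in\R$, and suppose that $\Gamma_0=\Gamma_1\cap g_0^{-1}\Gamma_2g_0$ has finite index in $\Gamma_1$ and in $g_0^{-1}\Gamma_2g_0$. The image of a Haar measure on $\Gamma_0\backslash G$ under $\Gamma_0g\mapsto(\Gamma_1g,\Gamma_2g_0gu_\tau)$ is a \emph{finite cover self-joining}.
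\end{defn}

A discrete group $\Gamma$ is of \emph{divergence type} if $\sum_{\gamma\in\Gamma}e^{-d(o,\gamma o)}=\infty$ for $o\in\mathbb H^2$, and of \emph{convergence type} otherwise. In the first case the geodesic flow is conservative and ergodic, Brownian motion on $\Gamma\backslash\mathbb H^2$ is recurrent, and the horocycle flow is ergodic. In the second case almost every geodesic leaves every compact set. See \cite[Chapter 7]{Aa} and \cite{Ka}.

\begin{thm}\label{main}
Let $\Gamma_1$ be of divergence type and of infinite covolume, and let $\Gamma_2$ be arbitrary. Then every ergodic $U$-joining on $Z$ is a finite cover self-joining.
\end{thm}

The surface $\Gamma_1\backslash\mathbb H^2$ may have cusps, arbitrarily short closed geodesics and arbitrarily large embedded discs. The theorem has the following converse.

\begin{thm}\label{converse}
Let $\Gamma_1$ be of convergence type, and suppose that $U$ acts ergodically on $X_1$. Then there are uncountably many groups $\Gamma_2$, no two commensurable up to conjugation, for which the horocycle flows on $X_1$ and $X_2$ are measurably isomorphic.
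\end{thm}

This applies to $\mathbb Z^d$-covers of compact surfaces with $d\ge3$, by \cite{Re,BL}. So the main theorem of \cite{Pan} fails for each such $d$. The graph of an isomorphism of ergodic flows is an ergodic joining, and the two theorems therefore give a dichotomy.

\begin{cor}
Let $\Sigma=\Gamma_1\backslash\mathbb H^2$ have infinite area and an ergodic horocycle flow. The following are equivalent:
\begin{enumerate}
\item the geodesic flow of $\Sigma$ is ergodic;
\item for every $\Gamma_2$, all ergodic $U$-joinings on $Z$ are finite cover self-joinings;
\item every hyperbolic surface whose horocycle flow is measurably isomorphic to that of $\Sigma$ is isometric to $\Sigma$.
\end{enumerate}
When they hold, every isomorphism $X_1\to X_2$ of horocycle flows is almost everywhere of the form $\Gamma_1g\mapsto\Gamma_2g_0gu_\tau$, with $\Gamma_2=g_0\Gamma_1g_0^{-1}$.
\end{cor}

Astala and Zinsmeister \cite{AZ} found the same dividing line for Mostow rigidity of Fuchsian groups. We also obtain the classification of factors.

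\begin{cor}\label{factor}
Let $\Gamma$ be of divergence type and of infinite covolume. Every $\sigma$-finite factor of the horocycle flow on $\Gamma\backslash G$ is isomorphic to a projection $\Gamma\backslash G\to\Gamma_0\backslash G$. Here $\Gamma_0$ is discrete, may have torsion, and contains $\Gamma$ with finite index.
\end{cor}

\subsection*{On the proof of Theorem \ref{main}}
The earlier proofs follow two nearby horocycles until they separate, and need the orbits to visit a good compact set while this happens. They therefore need the return times to be spread out at \emph{all} large scales; this is Pan's window property. On a general surface of divergence type we know much less: for a sparse sequence of $T$, the returns fill a proportion $(\log T)^{-2}$ of $[-T,T]$. We replace the window property by the following estimate, which holds on every hyperbolic surface. In it, $E$ denotes differentiation along $U$ and $\inj$ is the injectivity radius defined below.

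\begin{thm}\label{key}
There is an absolute constant $\kappa>0$ with the following property. Let $X=\Gamma\backslash G$ and $f=Ef_0$ with $f_0\in C_c^\infty(X)$. Let $N\ge2$ and $t\ge6\log N$, and let $\theta$ be a finitely supported signed measure on $X$ with $|\theta|(X)\le1$. Suppose that $\inj\ge N^5e^{-t}$ on $\supp\theta$, and that every ball of radius $N^5e^{-t}$ has $|\theta|$-mass at most $1/N$. Then
\[
\int_0^1\Big|\int f(yu_ra_{-t})\,d\theta(y)\Big|\,dr\ll_{f_0}N^{-\kappa}.
\]
\end{thm}

This is analogous to the quantitative Glasner property of linear actions on tori \cite{BF}. We use it twice, each time with $N$ a power of $t$.

First, it shows that a long typical piece of a $\Delta(U)$-orbit, rescaled by the geodesic flow, passes through very few distinct positions. Two parts of it must then nearly coincide. Comparing them shows that the joining is $\Delta(A)$-invariant after a translation. The comparison of horocycle arcs through the Bruhat decomposition is in the spirit of Landesberg--Lindenstrauss \cite{LL}.

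Second, a $\Delta(AU)$-invariant joining that is not algebraic produces many elements of $G$ that roughly preserve the set of returning geodesics of length $t$. The spectral theorem gives a lower bound for the correlation after a random walk of $\log t$ steps in these elements. Theorem \ref{key} gives a smaller upper bound, provided the walk spreads out. This scheme is familiar from Bourgain--Gamburd \cite{BG}, where the elements are assumed Diophantine. We need no such assumption, because the available resolution $e^{-t}$ is doubly exponential in the number of steps. At that resolution, spreading follows from the height gap theorem and the arithmetic Nullstellensatz.

\subsection*{Notational convention}
\begin{enumerate}
\item Functions are real valued, $m$ is a Haar measure on $X=\Gamma\backslash G$, and $(g\cdot f)(x)=f(xg)$. The generators of $u_t,a_t,u_t^+$ are $E,H,E^+$.
\item We fix a left-invariant Riemannian metric $d$ on $G$, use it on all quotients, and write $|g|=d(g,e)$. We let $\inj(y)$ be the minimum of $1$ and $\inf\{|h|:h\ne e,\ yh=y\}$. For bounded $r$, right translation by $u_ra_s$ changes distances and $\inj$ by a factor $O(e^{|s|})$.
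\item We will often use the identities
\begin{gather}
a_su_r=u_{e^sr}a_s,\qquad u_r^+a_{-s}=a_{-s}u^+_{e^{-s}r},\notag\\
a_su_{-r}hu_ra_{-s}=\begin{pmatrix}h_{11}-rh_{21}&e^sp_h(r)\\ e^{-s}h_{21}&h_{22}+rh_{21}\end{pmatrix},\label{shear}\\
u^+_\gamma u_q=u_{q/(1+\gamma q)}\,a_{-2\log(1+\gamma q)}\,u^+_{\gamma/(1+\gamma q)},\label{bruhat}
\end{gather}
where $p_h(r)=h_{12}+(h_{11}-h_{22})r-h_{21}r^2$. For $h$ near the identity, the largest coefficient of $p_h$ is comparable to $|h|$.
\end{enumerate}

\section{Recurrence of horocycles}

The first lemma is a standard non-divergence argument (compare \cite{KM}). We prove it because the constants must not depend on $\Gamma$.

\begin{lem}\label{nondiv}
Let $t\ge0$, $0<\delta<1$ and $\inj(y)\ge e^{-t}$. Then:
\begin{enumerate}
\item $|\{r\in[0,2]:\inj(yu_ra_{-t})<\delta\}|\ll\delta^{1/2}$;
\item if $d(y,y')\ge e^{-t}$, then $|\{r\in[0,2]:d(yu_ra_{-t},y'u_ra_{-t})<\delta\}|\ll\delta^{1/4}$.
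\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. For $h\in\SL(\R)$, let $P_h(r)$ be the Euclidean norm of $a_tu_{-r}hu_ra_{-t}-I$. By \eqref{shear}, $P_h^2$ is a polynomial of degree at most $4$. If $|h|\ge e^{-t}$, then $\sup_{[0,2]}P_h$ exceeds an absolute constant $\epsilon_0>0$. For such $h$, for $\epsilon\le\epsilon_0$, and for a component $J$ of $\{r\in[0,2]:P_h(r)<\epsilon\}$, Lagrange interpolation gives
\begin{equation}\label{good}
|\{r\in J:P_h(r)<\delta'\}|\ll(\delta'/\epsilon)^{1/2}|J|.
\end{equation}

For (1), let $h$ range over the lifts of the primitive elements fixing $y$, taken up to inversion. If $\epsilon$ is a small absolute constant, the sets $\{P_h<\epsilon\}$ are disjoint by the Margulis lemma. If $\inj(yu_ra_{-t})<\delta$, then $P_h(r)\ll\delta$ for one of these $h$. Now sum \eqref{good}.

For (2), let $h$ range over the solutions of $yh=y'$ and take $\epsilon=\sqrt\delta$. There are finitely many components $J$ in all, so some subfamily has the same union and multiplicity at most two. Suppose that $P_h(r)\ll\delta$, and pick $J\ni r$ in the subfamily. If $J$ belongs to $h$, then $r$ is counted by \eqref{good}. Otherwise $\inj(yu_ra_{-t})\ll\sqrt\delta$, and $r$ is counted by (1).
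\end{proof}

\begin{cor}\label{loglaw}
For almost every $y\in X$ we have $\inj(ya_s)\ge s^{-4}$ for all large $s$.
\end{cor}

\begin{proof}
Lemma \ref{nondiv}(1) also holds with $u_r^+a_t$ in place of $u_ra_{-t}$. Hence, in a given compact set, the points with $\inj(ya_s)<s^{-3}$ have measure $O(s^{-3/2})$. Apply the Borel--Cantelli lemma along integers $s$.
\end{proof}

\begin{lem}\label{returns}
Let $\Gamma$ be of divergence type and $0\le\varphi\in C_c(X)$. For almost every $x$ with $\varphi(x)>0$, there are arbitrarily large $t$ with
\[
\int_{-e^t}^{e^t}\varphi(xu_p)\,dp\ge e^tt^{-2}.
\]
\end{lem}

\begin{proof}
Let $K=\supp\varphi$, and let $B_t$ be the set of $x$ for which $xa_t\in K$ and the inequality fails. We have
\[
\int_{B_t}\varphi\,dm=\int_Xe^{-t}\int_0^{e^t}(\varphi1_{B_t})(xu_p)\,dp\,dm(x).
\]
The inner average vanishes unless $xu_p\in B_t$ for some $p\in[0,e^t]$. In that case it is less than $t^{-2}$, and $xa_t\in Ku_{[-1,0]}$. So $\int_{B_t}\varphi\,dm\ll t^{-2}$, and almost every $x$ with $\varphi(x)>0$ lies in $B_t$ for only finitely many integers $t$. By recurrence, $xa_t\in K$ for infinitely many integers $t$.
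\end{proof}

\begin{lem}\label{dense}
Suppose that $X$ has infinite volume and that $U$ acts ergodically on it.
\begin{enumerate}
\item The functions $Ef_0$, for $f_0\in C_c^\infty(X)$, are dense in $L^2(X)$.
\item Let $X'=\Gamma'\backslash G$, and let $\sigma\ne0$ be a measure on $X'\times X$ whose projections are bounded by Haar measures. Then $\sigma(f_1\otimes Ef_0)\ne0$ for some $f_1\in C_c^\infty(X')$ and $f_0\in C_c^\infty(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
A function in $L^1(X)$ or $L^2(X)$ that annihilates every $Ef_0$ is $U$-invariant, hence constant, hence zero. This proves (1). For (2), apply it to the density of the finite measure $\sigma(f_1\otimes\cdot\,)$.
\end{proof}

\section{Equidistribution of separated points}

\subsection{Key lemma}
Let $\|\cdot\|_k$ be the $L^2$ Sobolev norm of order $k$ on $X$. We do not assume a spectral gap. Instead we use the fact that a slowly decaying matrix coefficient is also slowly varying. The differential equation in the next proof is the one used by Ratner in \cite{Ra4}.

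\begin{lem}\label{coeff}
Let $g,v\in C_c^\infty(X)$ and $M(s)=\langle a_{-s}\cdot g,v\rangle$. For $j\ge1$ and $s\ge1$,
\[
|M^{(j)}(s)|\ll_j\big(s^{-j}\|g\|_1+e^{-s/5}\|g\|_{j+1}\big)\|v\|_1.
\]
\end{lem}

\begin{proof}
By direct integral decomposition, it suffices to prove this uniformly for smooth vectors in irreducible unitary representations. Such a representation is either almost $L^4$, or its Casimir operator $H^2-H+EE^+$ equals $-\nu(1-\nu)$ with $0\le\nu\le1/4$.

In the first case, the theorem of Cowling--Haagerup--Howe \cite{CHH} gives $|M(s)|\ll e^{-s/5}\|g\|_1\|v\|_1$. Apply this to $H^jg$.

In the second case,
\[
M''+M'+\nu(1-\nu)M=e^{-s}\langle a_{-s}\cdot E^+g,Ev\rangle .
\]
The left side is $D'+(1-\nu)D$, where $D=M'+\nu M$. Hence $|D(s)|\ll e^{-s/2}\|g\|_1\|v\|_1$, and then $|M(s)|\ll e^{-\nu s}\|g\|_1\|v\|_1$. The bound for $D$, applied to $g,Hg,\dots,H^{j-1}g$, gives
\[
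M^{(j)}=(-\nu)^jM+O_j(e^{-s/2}\|g\|_j\|v\|_1).
\]
Finally, $\nu^je^{-\nu s}\ll_js^{-j}$.
\end{proof}

The key lemma bounds the correlation of two functions at lag $T$ along a much longer horocycle arc. Correlations of this kind were used by Venkatesh \cite{Ve}. The commutator identity in the proof is the one behind mixing by shearing \cite{FU}.

\begin{lem}[Key lemma]\label{corr}
There are an absolute constant $C$ and numbers $\eta_j>0$, for $j\ge2$, with the following property. Fix $f_0,f_1\in C_c^\infty(X)$ and $0\le\chi\in C_c^\infty(\R)$. Put $K=(\supp f_1)\,u^+_{[-1,1]}a_{[-2,2]}$ and
\[
\cA(g)=\int\chi(r)\,g(yu_ra_{-s})\,dr.
\]
Suppose that $2\le B\le e^{\eta_js}$, $\inj(y)\ge1/B$, $1\le|T|\le B$, $\rho\ge1/B$ and $\cA(1_K)\le\rho$. Then
\[
\big|\cA\big(f_1\,(u_T\cdot Ef_0)\big)\big|\ll_{f_0,f_1,\chi,j}\frac{\rho}{|T|}\Big(1+\frac{B^{C/j}}s\Big).
\]
\end{lem}

\begin{proof}
Let $g=f_1\,(u_T\cdot f_0)$. Its derivatives of order $k$ are $O_k(B^{2k})$. Since $\operatorname{Ad}(u_{-T})H=H+TE$,
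\[
Tf_1\,(u_T\cdot Ef_0)=Hg-(Hf_1)(u_T\cdot f_0)-f_1\,(u_T\cdot Hf_0).
\]
The last two terms are $O(1_K)$, so it suffices to bound $\cA(Hg)$.

Let $\chi_0\ge0$ be a smooth function of integral one supported in $[-1,1]$, and put $\delta=B^{-6}$. Let $v$ be the density of the image of
\[
\chi(r)\,\delta^{-1}\chi_0(c/\delta)\,\chi_0(r')\,dr\,dc\,dr'
\]
under $(r,c,r')\mapsto yu_ra_cu^+_{r'}$. Then $\|v\|_1\ll B^{C'}$ with $C'$ absolute. Put $M(s')=\langle a_{-s'}\cdot g,v\rangle$. We have
\[
yu_ra_cu^+_{r'}a_{-s'}=yu_ra_{-s}\,a_{s-s'+c}\,u^+_{e^{-s'}r'}.
\]
Hence $|M|\ll\rho$ on $[s-1,s+1]$, and $M'(s)=-\cA(Hg)+O(\delta B^4)$. The error is $O(\rho)$.

If $\eta_j$ is small enough, Lemma \ref{coeff} gives $|M^{(j)}|\ll B^{C'+2}s^{-j}$ on $[s-1,s+1]$. The Landau--Kolmogorov inequality on this interval,
\[
\sup|M'|\ll_j\sup|M|+(\sup|M|)^{1-1/j}(\sup|M^{(j)}|)^{1/j},
\]
now proves the lemma with $C=C'+3$.
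\end{proof}

\subsection{Proof of Theorem \ref{key}}
We may assume that $N$ is large. Let $n$ be a large absolute integer, to be fixed in Step 1, and put
\[
R=N^{4.99/n},\qquad s_i=5\log N-i\log R\quad(0\le i\le n).
\]
Thus $s_n=0.01\log N$. Fix a smooth $\chi$ with $1_{[0,2]}\le\chi\le1_{[-1,3]}$.

\smallskip\noindent\textbf{Step 1.} We claim that if $s\ge s_n$, $\inj(y)\ge1/R$ and $Re^{-s}\le d(y,y')\le2R^4e^{-s}$, then
\begin{equation}\label{pair}
\Big|\int\chi(r)f(yu_ra_{-s})f(y'u_ra_{-s})\,dr\Big|\ll R^{-1/4}.
\end{equation}
Write $y'=yh$ with $|h|=d(y,y')$, and put $T(r)=e^sp_h(r)$. On $[-1,3]$ we have $|T|,|T'|\ll R^4$, and $|T|\ge R^{1/2}$ outside a set of measure $O(R^{-1/4})$. By \eqref{shear},
\[
f(y'u_ra_{-s})=f(yu_ra_{-s}u_{T(r)})+O(R^8e^{-s}).
\]
Replace $r$ by $r+R^{-5}r'$ and average over $r'$ against $\chi_0$. Freezing $\chi$ and $T$ at $r$ costs $O(1/R)$. The integral over $r'$ is then of the form in Lemma \ref{corr}, with $f_1=f$, base point $yu_ra_{-5\log R}$ and depth $s-5\log R$.

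Take $\rho=1$ and $B=R^7$, and choose $j$ with $7C/j\le1/4$. If $n$ is large enough, then $R^8e^{-s}\le1/R$ and $B\le e^{\eta_j(s-5\log R)}$. The lemma bounds the integral over $r'$ by $O(R^{1/4}/|T(r)|)$, and \eqref{pair} follows.

\smallskip\noindent\textbf{Step 2.} Let $r_0,\dots,r_{n+1}$ be independent and uniform on $[0,1]$. Put
\[
g_0=u_{r_0}a_{-(t-s_0)},\qquad g_i=g_{i-1}u_{r_i}a_{-\log R}\quad(1\le i\le n),\qquad g=g_nu_{r_{n+1}}a_{-s_n}.
\]
Then $g=u_ra_{-t}$, where the law of $r$ is within $O(1/N)$ of the uniform law on $[0,1]$ in total variation. So it suffices to bound $\mathbb E|\int f(yg)\,d\theta(y)|$. Note that $g_i=u_ra_{-(t-s_i)}$ and $g=g_iu_{r'}a_{-s_i}$, where $r$ and $r'$ have densities at most $1_{[0,2]}$, and $r'$ is independent of $r_0,\dots,r_i$.

Let $\theta_i$ be the image of $|\theta|$ under $y\mapsto yg_i$. Put $\delta_i=Re^{-s_i}$, $D_i=R^3\delta_i$ and $\beta=1/(4n)$. We say that $y\in\supp\theta$ \emph{stops at $i$} if $i<n$ is the first index with
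\[
\theta_i\big(B(yg_i,D_i)\big)\ge N^\beta\,\theta_i\big(B(yg_i,\delta_i)\big).
\]
This event depends only on $r_0,\dots,r_i$.

\smallskip\noindent\textbf{Step 3.} Consider the points that never stop. If $d(yg_{i+1},y'g_{i+1})<\delta_{i+1}$, then $d(yg_i,y'g_i)\ll R^2\delta_i$, so this distance is less than $D_i$. Hence a point that never stops satisfies
\[
\theta_n\big(B(yg_n,\delta_n)\big)\le N^{1/4}\,\theta_0\big(B(yg_0,\delta_0)\big).
\]
Since $e^{-(t-s_0)}=N^5e^{-t}$, the hypotheses and Lemma \ref{nondiv}(2) give
\[
\mathbb E\int\theta_0\big(B(yg_0,\delta_0)\big)\,d|\theta|(y)\ll N^{-1}+\delta_0^{1/4}\ll N^{-1}.
\]
After discarding expected mass $O(N^{-1/2})$, we may therefore assume that $\theta_n(B(yg_n,\delta_n))\le N^{-1/4}$.

If $f(yg)\ne0$, then $yg_n\in(\supp f)\,a_{s_n}u_{[-1,0]}$. This set is covered by $O(e^{8s_n})=O(N^{0.08})$ balls of radius $\delta_n/2$. So the points that never stop contribute $O(N^{-1/6})$.

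\smallskip\noindent\textbf{Step 4.} Consider the points that stop at $i$. By Lemma \ref{nondiv}(1), those with $\inj(yg_i)<1/R$ have expected mass $O(R^{-1/2})$, and we discard them.

Partition $X$ into the Voronoi cells $W$ of a maximal $D_i$-separated set. Let $W^+$ be the ball of radius $2D_i$ about the center of $W$. These balls have bounded overlap, because $X$ inherits the doubling property of $G$ at small scales.

Condition on $r_0,\dots,r_i$, and let $S_W$ be the set of remaining $y$ with $yg_i\in W$. Then
\[
\mathbb E\Big|\int_{S_W}f(yg)\,d\theta\Big|^2\le\int\chi(r)\Big|\int_{S_W}f(yg_iu_ra_{-s_i})\,d\theta(y)\Big|^2dr.
\]
Expand the square. By the stopping rule, the pairs with $d(yg_i,y'g_i)<\delta_i$ have mass at most $N^{-\beta}\theta_i(W^+)^2$. All other pairs satisfy \eqref{pair}. So the right side is $O((N^{-\beta}+R^{-1/4})\,\theta_i(W^+)^2)$. Taking square roots and summing over $W$ and $i$ completes the proof. \qed

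\section{Anti-concentration for generic tuples}

This section adapts Breuillard's method of combining heights, ping-pong and the Nullstellensatz \cite{Br2}. See also the uniform spectral gaps of Becker--Breuillard \cite{BB}. What we need is a spectral radius that tends to zero while the word length stays bounded.

Let $h$ be the absolute logarithmic Weil height. We use two known theorems.

\begin{thm}[Breuillard {\cite[\S1]{Br1}}]\label{gap}
There are absolute constants $N_0\ge3$ and $\epsilon_0>0$ with the following property. If a finite subset of $\SL(\Qb)$ generates a group that is not virtually solvable, then some word of length at most $N_0$ in its elements has an eigenvalue of height greater than $\epsilon_0$.
\end{thm}

\begin{thm}[Krick--Pardo--Sombra {\cite[Theorem 1]{KPS}}]\label{null}
Let $P_1,\dots,P_l\in\mathbb Z[x_1,\dots,x_k]$ have degrees at most $D$, coefficients at most $e^{D'}$ in absolute value, and no common complex zero. Then some nonzero integer equals $\sum Q_iP_i$, where the $Q_i\in\mathbb Z[x_1,\dots,x_k]$ have degrees $O_k(D^k)$ and coefficients at most $\exp O_k(D^k(D'+\log l+D))$.
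\end{thm}

Words may contain inverses. We call a tuple $(b_1,\dots,b_n)$ in $\SL(\mathbb C)$ \emph{generic} if the following hold for all $i\ne j$.
\begin{enumerate}
\item[(G1)] The matrices $b_i^{60}$ and $b_j^{60}$ have no common eigenvector.
\item[(G2)] If $a$ is a word of length at most $N_0$ in letters other than $b_i$ and $b_j$, and $\tr a\ne\pm2$, then $b_iab_i^{-1}$ and $b_jab_j^{-1}$ have no common eigenvector.
\end{enumerate}
Two matrices in $\SL(\mathbb C)$ have a common eigenvector exactly when their commutator has trace $2$. So genericity depends only on which members of a finite list of integer polynomials vanish at the tuple. It passes to subtuples.

A virtually solvable subgroup of $\SL(\mathbb C)$ is reducible, or normalizes a torus, or maps onto $A_4$, $S_4$ or $A_5$ in $\PSL(\mathbb C)$. Hence (G1) implies that $\langle b_i,b_j\rangle$ is not virtually solvable.

\begin{lem}\label{algebraic}
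There is an absolute constant $N_1$ with the following property. For a generic tuple in $\SL(\Qb)$ with $n\ge2N_0$, there is a symmetric probability measure on the words of length at most $N_1$ whose convolution operator on $\ell^2(\PSL(\Qb))$ has norm at most $4/\sqrt n$.
\end{lem}

\begin{proof}
Among the words of length at most $N_0$, choose a word $a$ whose eigenvalue $\alpha$ has the largest height. By Theorem \ref{gap}, $h(\alpha)>\epsilon_0$. Call an algebraic number \emph{small} if its height is $O(h(\alpha))$, with an absolute constant. Boundedly many field operations preserve smallness.

The traces of words of length at most $3$ are small. By the Fricke--Vogt identities, the trace of any word is a polynomial over $\mathbb Q$ in these. So the traces of all words of bounded length are small.

Conjugate the tuple so that $a$ is diagonal. The diagonal entries of a matrix $b$ are determined by $\alpha$, $\tr b$ and $\tr ab$. Applying this to $b_i$ and to $b_ib_j$, we find that all diagonal entries and all products $(b_i)_{12}(b_j)_{21}$ are small. By (G1), some $(b_i)_{12}$ and some $(b_j)_{21}$ are nonzero. After a diagonal conjugation that makes the first equal to $1$, all entries of the tuple are small.

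For the $M\ge n/2$ indices $j$ that do not occur in $a$, put $w_j=b_ja^kb_j^{-1}$. Here $k$ is an absolute constant chosen below. Take three of these indices, a sign for each, and a nonzero vector $x\in\Qb{}^2$. Work in a number field that contains all the data, with sup norms $\|\cdot\|_v$ and with the weights $n_v$ that define $h$.

By (G2), the six rows of the three matrices $b_j^{-1}$ are pairwise independent. Their entries are small. Hence there are $C_v\ge1$, with $\sum n_v\log C_v\ll h(\alpha)$, such that for all vectors $x'$
\[
\|b_jx'\|_v\ge\|x'\|_v/C_v,\qquad\max(|\ell x'|_v,|\ell'x'|_v)\ge\|x'\|_v/C_v,
\]
where $\ell,\ell'$ are any two of the rows. At each place, at most one row has $|\ell x|_v<\|x\|_v/C_v$. Therefore
\[
\log\frac{\|w_j^{\pm1}x\|_v}{\|x\|_v}\ge k\big|\log|\alpha|_v\big|-2\log C_v
\]
for two of the three indices. For the third, the same holds with $-k$ in place of $k$. Let $\xi\in\mathbb P^1(\Qb)$ be the line through $x$. Summing over the three indices and over $v$ gives
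\[
\sum_j\big(h(w_j^{\pm1}\xi)-h(\xi)\big)\ge2k\,h(\alpha)-O(h(\alpha)),
\]
which is positive for a suitable absolute $k$. So for each $\xi$, at most four of the $2M$ elements $w=w_j^{\pm1}$ satisfy $h(w\xi)\le h(\xi)$.

Fix $\xi_0$, and call $(g,w)$ \emph{inward} if $h(wg\xi_0)\le h(g\xi_0)$. At least one of $(g,w)$ and $(wg,w^{-1})$ is inward. For a unit vector $\phi\in\ell^2(\PSL(\Qb))$, the Cauchy--Schwarz inequality gives
\[
\frac1{2M}\Big|\sum_{g,w}\phi(g)\phi(wg)\Big|\le\frac1M\sum_{\text{inward}}|\phi(g)\phi(wg)|\le\frac{\sqrt4\sqrt{2M}}M\le\frac4{\sqrt n}.
\]
Thus the uniform measure on the words $w_j^{\pm1}$ has the required property.
\end{proof}

\begin{prop}\label{anti}
Let $\mathbf b$ be a generic tuple in $\SL(\R)$ with $n\ge2N_0$. There is $C=C(\mathbf b)$ with the following property. For each $l\ge2$ there is a symmetric probability measure $\mu$ on $G$, supported on the words of length at most $N_1$ in $\mathbf b$, such that
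\[
\mu^{*l}\big(B(g,e^{-l^C})\big)\le(4/\sqrt n)^l\qquad\text{for all }g\in G.
\]
\end{prop}

\begin{proof}
Put $\delta=e^{-l^C}$. Let $\mathcal W$ be the set of words $w$ of length at most $2N_1l$ with $|w(\mathbf b)|<2\delta$. Consider the following equations in the entries of a tuple $\mathbf x$ and one further variable $\zeta$:
\begin{itemize}
\item $\det x_i=1$ for each $i$;
\item $P(\mathbf x)=0$ for each $P$ in the list defining genericity that vanishes at $\mathbf b$;
\item $\zeta\prod P(\mathbf x)=1$, the product being over the rest of the list;
\item $w(\mathbf x)=\pm I$ for each $w\in\mathcal W$, with the sign for which $w(\mathbf b)$ is close to $\pm I$.
\end{itemize}
The degrees, the logarithms of the coefficients and the logarithm of the number of equations are all $O_{\mathbf b}(l)$. At $\mathbf b$, with the appropriate $\zeta$, each equation holds up to an error $O(\delta)$.

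If the system had no solution, evaluating the identity of Theorem \ref{null} at this point would give $1\le e^{l^{C'}}\delta$, with $C'$ depending only on $\mathbf b$. This is false when $C>C'$. So there is a solution $\mathbf b'$ over $\Qb$. It is generic, and every word of $\mathcal W$ is trivial at $\mathbf b'$ in $\PSL(\Qb)$.

Take the measure on words that Lemma \ref{algebraic} gives for $\mathbf b'$, and let $\mu$ be its image at $\mathbf b$. Then
\[
\mu^{*l}(B(g,\delta))^2\le\mu^{*2l}(B(e,2\delta)).
\]
The right side is at most the return probability at time $2l$ of the walk at $\mathbf b'$. This is at most $(4/\sqrt n)^{2l}$.
\end{proof}

\section{Joining classification}

Let $\Gamma_1$ and $\Gamma_2$ be as in Theorem \ref{main}, and let $\lambda$ be an ergodic $U$-joining with projections $m_1$ and $m_2$. We write $zg$ for the diagonal action on $Z$. The $U$-action is conservative on $X_1$ by Lemma \ref{returns}, hence also on $Z$. It is ergodic on $X_2$, and $X_2$ has infinite volume, so Lemma \ref{dense} applies to $X_2$.

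Let $\cC\subset L^1(\lambda)$ be the span of $C_c(Z)$, $C_c(X_1)$ and $C_c(X_2)$, all regarded as spaces of functions on $Z$. Fix $0\le\varphi\in C_c(X_1)$ with $m_1(\varphi)=1$.

\subsection{$\Delta(A)$-invariance}

\begin{prop}\label{dilation}
For every $0<c_0<1/100$ there are $c\in[-5c_0,-c_0]$ and $\tau\in\R$ such that $\lambda$ is invariant under $(a_c,a_cu_\tau)$.
\end{prop}

\begin{proof}
By Lemma \ref{dense}, choose $f_1\in C_c^\infty(X_1)$ and $f=Ef_0$, with $f_0\in C_c^\infty(X_2)$, such that $\lambda(f_1\otimes f)=1$. Put $\epsilon=(c_0/100)^2$.

Hopf's ratio theorem, Egorov's theorem and Corollary \ref{loglaw} give a set $\cG\subset Z$ with $\int_{Z\setminus\cG}\varphi\,d\lambda<\epsilon$ and with two properties.
\begin{itemize}
\item For each $F\in\cC$, the ratio of the integrals of $F$ and $\varphi$ along $z'u_{[0,T]}$, or along $z'u_{[-T,T]}$, tends to $\lambda(F)$ uniformly in $z'\in\cG$.
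\item There is $s_0$ such that, for $z'\in\cG$ and $s\ge s_0$, both coordinates of $z'a_s$ have $\inj\ge s^{-4}$.
\end{itemize}
Choose $z=(x,y)$ that satisfies Lemma \ref{returns} and also the ratio theorem for $\varphi1_{Z\setminus\cG}$. Let $t\to\infty$ along the times given by that lemma. Put $Q=\lceil t^{C_1}\rceil$, where $C_1$ is a large absolute constant fixed in Step 2.

\smallskip\noindent\textbf{Step 1.} We find an interval on which the returns are evenly spread. Let $\omega$ be the measure $\varphi(xu_p)\,dp$ on $[-e^t,e^t]$. After normalization, its density with respect to the uniform measure is $O(t^2)$, so its relative entropy is $O(\log t)$.

Consider the partitions of $[-e^t,e^t]$ into $Q^{3i}$ equal intervals, for $0\le i\le t/(6\log Q)$. By the chain rule, for some $i$ the conditional relative entropy of partition $i+1$ given partition $i$ is $O((\log t)^2/t)$. By the inequalities of Pinsker and Markov, there is an interval $I$ in partition $i$ with the following properties. It is divided into $Q^3$ \emph{blocks} $J$ of length $L\ge e^{t/2}$, and
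\[
\rho:=\frac{\omega(I)}{|I|}\ge t^{-3},\qquad\sum_J|\omega(J)-\rho L|=o(\omega(I)),
\]
\[
\omega\{p\in I:zu_p\notin\cG\}\le3\epsilon\,\omega(I).
\]

Call a block \emph{regular} if it contains some $p$ with $zu_p\in\cG$, and if it and its ten neighbors on each side lie in $I$ and have mass in $[\rho L/2,2\rho L]$. Call a point regular if its block is. The irregular points have measure at most $7\epsilon|I|$.

Let $p$ be regular and $0\le F\in\cC$. Applying the ratio theorem at a point of $\cG$ in the same block gives, uniformly in $p$,
\begin{equation}\label{regular}
\begin{aligned}
\int_{-2L}^{2L}F(zu_{p+q})\,dq&\ge\big(\tfrac12\lambda(F)-o(1)\big)\rho L,\\
\int_{-8L}^{8L}F(zu_{p+q})\,dq&\le\big(42\lambda(F)+o(1)\big)\rho L.
\end{aligned}
\end{equation}
Moreover, both coordinates of $zu_pa_s$ satisfy
\begin{equation}\label{thick}
\inj\gg t^{-4}\qquad(\log L\le s\le2t).
\end{equation}

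Let $\cD$ be the set of regular $p$ in the middle half of $I$ such that irregular points have proportion at most $\sqrt\epsilon$ in every subinterval of $I$ containing $p$. By the Hardy--Littlewood maximal inequality, $|\cD|\ge|I|/3$.

\smallskip\noindent\textbf{Step 2.} We find two nearly coinciding arcs. Define $s$ by $e^s=|I|/Q=LQ^2$, and write $z_p=(x_p,y_p)=zu_pa_s$. For $p\in\cD$ we have $\omega([p,p+e^s])\ge\rho e^s/4$. The ratio theorem, applied at a point of $\cG$ within $L$ of $p$, gives
\begin{equation}\label{correlated}
\int_0^1(f_1\otimes f)(z_pu_ra_{-s})\,dr\gg t^{-3}.
\end{equation}

Put $\delta=t^{-5}$. By \eqref{bruhat}, replacing $z_p$ by $z_pg$ with $|g|\ll\delta$ changes this integral by $O(\delta)$. Hence the function $x'\mapsto\int_0^1|f_1|(x'u_ra_{-s})\,dr$ is $\gg t^{-3}$ on $B(x_p,\delta)$. Its integral over $X_1$ is $m_1(|f_1|)$, and these balls have volume $\gg\delta^3$ by \eqref{thick}. So the points $x_p$, for $p\in\cD$, are covered by $O(t^{18})$ balls of radius $2\delta$.

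Choose $\gg Q$ points of $\cD$ that are $e^s$-separated. By pigeonholing, $\gg Qt^{-33}$ of them lie within $\delta^3|I|$ of each other and satisfy $x_p=\bar xg_p$, with a common $\bar x$ and with $|g_p|\le2\delta$. Put $\bar y_p=y_pg_p^{-1}$. Then \eqref{correlated} also holds for $(\bar x,\bar y_p)$.

Let $\theta$ be the average of the Dirac masses at these $\bar y_p$. Then
\[
\int_0^1\Big|\int f(y'u_ra_{-s})\,d\theta(y')\Big|\,dr\gg t^{-3}.
\]
So the conclusion of Theorem \ref{key} fails for $N=t^{4/\kappa}$. By \eqref{thick}, its hypothesis on $\inj$ holds. Hence some ball of radius $N^5e^{-s}$ has $\theta$-mass greater than $1/N$. If $C_1$ is large, this ball contains $\bar y_p$ and $\bar y_{p'}$ for two distinct points $p,p'\in\cD$. For them,
\begin{equation}\label{close}
z_{p'}=z_p\,(g,gk),\qquad|g|\ll\delta,\qquad|k|\le Q^{1/2}e^{-s}.
\end{equation}

\smallskip\noindent\textbf{Step 3.} We match the two arcs. Write $g=u_\beta a_\alpha u^+_\gamma$ with $\alpha,\beta,\gamma=O(\delta)$. Put $P=(p'-p)e^{-s}$, so that $1\le|P|\le\delta^3Q$.

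Since $x_{p'}=x_pu_P$, the nontrivial element $gu_{-P}$ fixes $x_p$. Let $e^{s'}=|P|/\delta$. Then $x_pa_{s'}$ is fixed by
\[
a_{-s'}gu_{-P}a_{s'}=u_{\beta e^{-s'}}\,a_\alpha\,u^+_{\gamma e^{s'}}\,u_{\pm\delta}.
\]
By \eqref{thick}, this forces $|\gamma|e^{s'}\ge\delta$. Thus $|\gamma|\ge1/(\delta Q)$, and $\ell:=e^s/\gamma$ satisfies $e^s\le|\ell|\le\delta|I|$.

For $0\le q/\ell\le1$, equations \eqref{shear}, \eqref{bruhat} and \eqref{close} give
\[
zu_{p'+q}=zu_{p+\phi(q)}\,a_{c(q)}\,u^+_{O(1/\ell)}\,\big(e,\ u_{\tau(q)}(I+O(e^{-t/4}))\big),
\]
where
\[
\phi(q)=\beta e^s+\frac{e^\alpha q}{1+q/\ell},\qquad c(q)=\alpha-2\log(1+q/\ell),\qquad\tau(q)=e^sp_k(qe^{-s}).
\]
Here $\phi'=e^{c}$. Since $|qe^{-s}|\le1/|\gamma|\le Q$, we also have
\[
|\tau|\ll Q^{1/2}\gamma^{-2}\le Q^3,\qquad L|\tau'|\ll Q^{-1/2},\qquad L|c'|\,(1+|\tau|)\ll Q^{-1/2}.
\]

By the definition of $\cD$, the values of $q$ for which $p'+q$ or $p+\phi(q)$ is irregular have measure at most $11\sqrt\epsilon\,|\ell|<c_0|\ell|$. So there is $q_0$, with $q_0/\ell\in[c_0,2c_0]$, for which both points are regular. Put $c=c(q_0)\in[-5c_0,-c_0]$ and $\tau=\tau(q_0)$. For $|q-q_0|\le8L$, the estimates above show that
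\begin{equation}\label{match}
d\big(zu_{p'+q},\ zu_{p+\phi(q)}(a_c,a_cu_\tau)\big)=o(1).
\end{equation}

\smallskip\noindent\textbf{Step 4.} We pass to the limit. Take a subsequence along which $c$ converges, and along which $\tau$ converges or $|\tau|\to\infty$. Let $w=zu_{p+\phi(q_0)}$, fix a smooth $\chi$ with $1_{[-2,2]}\le\chi\le1_{[-3,3]}$, and put
\[
\lambda_t(F)=\frac1{\rho L}\int\chi(q/L)\,F(wu_qa_c)\,dq.
\]
Write $F^g(z')=F(z'g)$. We have $\phi'\ge1/2$ near $q_0$. So \eqref{regular} and \eqref{match} give, for $0\le F\in\cC$,
\begin{equation}\label{bounds}
\begin{gathered}
\tfrac12\lambda(F^{a_c})-o(1)\le\lambda_t(F)\le42\lambda(F^{a_c})+o(1),\\
\lambda_t(F^{(e,u_\tau)})\le100\lambda(F)+o(1).
\end{gathered}
\end{equation}

Suppose that $\tau$ converges. Then the image of $\lambda$ under the limit of $(a_c,a_cu_\tau)$ is at most $200\lambda$. This image is $U$-invariant and projects to $m_1$, so it equals $\lambda$ by ergodicity. This is the assertion of the proposition.

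Suppose that $|\tau|\to\infty$. Let $\sigma_t$ be the image of $\lambda_t$ under $(x',y')\mapsto(y',y'u_\tau)$, and let $\sigma$ be a vague limit of the $\sigma_t$ on $X_2\times X_2$. By \eqref{bounds}, both projections of $\sigma$ are at most $100m_2$.

We check that $\sigma\ne0$. Choose $\varphi_2\in C_c(X_2)$, with $0\le\varphi_2\le1$, equal to $1$ on a very large compact set. Applying \eqref{bounds} to $\varphi$ and to $\varphi\,(1-\varphi_2)$ gives
\[
\int\varphi(x')\varphi_2(y')\varphi_2(y'u_\tau)\,d\lambda_t\ge\tfrac14
\]
for large $t$, as required.

Now let $h_0,h_1\in C_c^\infty(X_2)$. Apply Lemma \ref{corr} with $T=\tau$ and depth $\log L-c$, taking as base point the second coordinate of $wa_{\log L}$. By \eqref{thick}, we may take for $B$ a fixed power of $t$. By \eqref{bounds}, $\cA(1_K)\ll\rho$. Choosing $j$ so large that $B^{C/j}\le t$, we obtain
\[
|\sigma_t(h_1\otimes Eh_0)|\ll1/|\tau|\longrightarrow0.
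\]
This contradicts Lemma \ref{dense}(2), so this case does not occur.
\end{proof}

\begin{cor}\label{Ainv}
A translate of $\lambda$ by an element of $\{e\}\times U$ is $\Delta(AU)$-invariant.
\end{cor}

\begin{proof}
Let $S$ be the stabilizer of $\lambda$ in the group $\{(a_c,a_cu_\tau)\}$, which is isomorphic to the $ax+b$ group. It is closed. The group $S\cap(\{e\}\times U)$ is a proper closed subgroup of $\{e\}\times U$, by Lemma \ref{dense}(2). By Proposition \ref{dilation}, it is invariant under a nontrivial dilation, so it is trivial.

Hence $S$ is abelian. It lies in the centralizer of a dilation, which is a conjugate of $\Delta(A)$ by an element of $\{e\}\times U$. By Proposition \ref{dilation} again, $S$ is not discrete in this conjugate, so it is the whole of it.
\end{proof}

From now on we assume that $\lambda$ is $\Delta(AU)$-invariant.

\subsection{Fiber measures}
Disintegrate $\lambda$ over $X_1$. By $AU$-invariance, the fiber measure over $\Gamma_1g$ is the right translate $\nu_{g\infty}\,g$, where $\xi\mapsto\nu_\xi$ is a measurable map from $\partial\mathbb H^2$ to probability measures on $X_2$. It satisfies $\nu_{\gamma\xi}=\nu_\xi\gamma^{-1}$ for $\gamma\in\Gamma_1$.

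For $p\in\mathbb H^2$, let $\nu_p$ be the average of $\nu_\xi$ against the harmonic measure seen from $p$. These measures are mutually equivalent. We put $\nu=\nu_o$.

\begin{lem}\label{dichotomy}
Either $\lambda$ is a finite cover self-joining, or $\nu(yL)=0$ for every $y\in X_2$ and every proper closed connected subgroup $L<G$, including the trivial one.
\end{lem}

\begin{proof}
Suppose that some $yL$ has positive measure, with $\dim L\le2$ as small as possible. Let $\mathcal V$ be the family of all orbits of closed connected subgroups of this dimension. Two distinct members of $\mathcal V$ meet in a countable union of orbits of smaller dimension, and so in a null set. Hence the maximum
\[
M(p)=\max_{V\in\mathcal V}\nu_p(V)
\]
is attained.

The function $M$ is bounded, subharmonic and $\Gamma_1$-invariant, and it is continuous by Harnack's inequality. By recurrence of Brownian motion it is constant. Choose $V=yL$ with $\nu(V)=M$. By the maximum principle, $\nu_p(V)=M$ for all $p$.

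In particular $\nu(V\gamma)=M$ for all $\gamma\in\Gamma_1$, so the $\Gamma_1$-orbit of $V$ is finite. A subgroup of finite index in $\Gamma_1$ therefore normalizes $L$. Since $\Gamma_1$ is non-elementary, $L$ is trivial.

Thus $y=\Gamma_2g_0$ has a finite $\Gamma_1$-orbit, and almost every $\nu_\xi$ gives mass $M$ to each point of this orbit. So $\lambda$ dominates the image of a Haar measure on $(\Gamma_1\cap g_0^{-1}\Gamma_2g_0)\backslash G$. By ergodicity it equals such an image. Since $m_2$ is locally finite, $\Gamma_1\cap g_0^{-1}\Gamma_2g_0$ also has finite index in $g_0^{-1}\Gamma_2g_0$.
\end{proof}

We will use the rational ergodicity of the geodesic flow, in the following form (see also \cite[\S3.3 and Chapter 7]{Aa}).

\begin{thm}[Aaronson--Sullivan \cite{AS}]\label{AS}
If $\Gamma$ is of divergence type, there is a function $V(T)\to\infty$ such that, for all bounded Borel functions $h_1,h_2$ of compact support on $X$,
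\[
\frac1{V(T)}\int_0^T\!\!\int_Xh_1(x)h_2(xa_{-t})\,dm\,dt\longrightarrow m(h_1)m(h_2).
\]
\end{thm}

Let $V$ be this function for $X_1$, and normalize $dg$ so that it induces $m_1$.

\begin{lem}\label{mixing}
The group $\Gamma_2$ is of divergence type. For $\nu$-almost every $\Gamma_2s$, every bounded Borel function $\psi$ of compact support on $G$, and every $F\in\cC$,
\[
\frac1{V(T)}\int_0^T\!\!\int_G\psi(g)\,F(\Gamma_1ga_{-t},\Gamma_2sga_{-t})\,dg\,dt\longrightarrow\lambda(F)\int\psi\,dg.
\]
For $F$ a bounded Borel function of compact support on $X_2$, the same holds for every $s$.
\end{lem}

\begin{proof}
The action of $A$ is conservative on $X_1$, hence on $Z$, hence on $X_2$. This proves the first assertion.

For $F\in C_c(Z)$, consider the limit of $\int_0^TF(za_t)\,dt/\int_0^T\varphi(za_t)\,dt$. It is almost everywhere constant along $U$-orbits. Indeed, $|F(zu_ra_t)-F(za_t)|\le o(1)\varphi'(za_t)$ for some $\varphi'\in C_c(X_1)$, and $A$ is ergodic on $X_1$. So the limit is constant, and $A$ is ergodic on $Z$.

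Hence, for almost every $g$ and $\nu_{g\infty}$-almost every $y$, the point $z=(\Gamma_1g,yg)$ satisfies
\begin{equation}\label{back}
\int_0^TF(za_{-t})\,dt\Big/\int_0^T\varphi(za_{-t})\,dt\longrightarrow\lambda(F)\qquad\text{for all }F\in\cC.
\end{equation}
This property is invariant under $AU^+$, so it depends only on $y$ and on the endpoint $g0$. The pair $(g\infty,g0)$ is distributed in the product measure class. By Fubini's theorem, for $\nu$-almost every $y$ the property holds for almost every $g$.

Fix such a $y=\Gamma_2s$. By Egorov's theorem, the convergence in \eqref{back} is uniform in $g$ outside a subset of $\supp\psi$ of arbitrarily small measure. Integrate over a set of uniform convergence and apply Theorem \ref{AS} on both factors. For $F\in C_c(X_2)$, this shows that $V$ is also a normalizing function for $X_2$, which gives the last assertion.

For general $F\in\cC$, it gives the stated limit on the set of uniform convergence. The rest contributes little, by Theorem \ref{AS}, because $|F|$ is bounded by a sum of functions in $C_c(X_1)$ and $C_c(X_2)$.
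\end{proof}

\subsection{Proof of Theorem \ref{main}}
We assume the second alternative of Lemma \ref{dichotomy} and derive a contradiction. Choose a compact set $S\subset G$ that injects into $X_2$ and has positive $\nu$-measure. Take it so small that $SS^{-1}$ contains no nontrivial element of order dividing $60$. Call $s\in S$ \emph{good} if it satisfies Lemma \ref{mixing}.

\smallskip\noindent\textbf{Step 1.} We show that returns are roughly preserved by $SS^{-1}$. Choose compact sets $\Omega_0\subset G$ and $K_0\subset X_2$ with $|\Omega_0|\,m_2(K_0)=1$, and put $\Omega_{k+1}=SS^{-1}\Omega_k$. We construct compact sets $K_0\subset K_1\subset\dots\subset K_{N_1}$ such that the quantities
\[
e_k(b,t)=\big|\{g\in\Omega_k:\ \Gamma_2ga_{-t}\in K_k,\ \ \Gamma_2bga_{-t}\notin K_{k+1}\}\big|
\]
satisfy
\begin{equation}\label{tight}
\limsup_{T\to\infty}\frac1{V(T)}\int_0^Te_k(b,t)\,dt\le\frac1{100N_1^2}
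\end{equation}
whenever $b=s's^{-1}$ with $s$ and $s'$ good.

Given $K_k$, choose $\phi_2\in C_c(X_2)$ with $\phi_2\ge1_{K_k}$. Then choose $\phi_1\in C_c(X_1)$ and $\phi_3\in C_c(X_2)$, with values in $[0,1]$, such that $\lambda(\phi_2(1-\phi_1))$ and $\lambda(\phi_1(1-\phi_3))$ are very small. Put $K_{k+1}=K_k\cup\supp\phi_3$.

If $y\in K_k$ and $y'\notin K_{k+1}$, then for every $x\in X_1$
\[
\phi_2(y)(1-\phi_1(x))+\phi_1(x)(1-\phi_3(y'))\ge1.
\]
Substituting $g=sg'$ and applying Lemma \ref{mixing} to $s$ and to $s'$ gives \eqref{tight}.

\smallskip\noindent\textbf{Step 2.} We choose test functions and generators. Take nonnegative $\psi\in C_c^\infty(G)$ and $\phi\in C_c(X_2)$ that equal $1$ on $\Omega_{N_1}$ and $K_{N_1}$ respectively. By Lemma \ref{dense}(1), choose $f=Ef_0$ and then $c_1>0$ with
\[
16\|\psi\|_2^2\,\|f-\phi\|_2^2\le\tfrac14,\qquad c_1\|\psi\|_2^2\,\|f\|_2^2\le\tfrac14.
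\]
Define elements of $L^2(G)$ by
\[
\Phi_t(g)=\psi(g)f(\Gamma_2ga_{-t}),\qquad\Phi_t'(g)=\psi(g)\phi(\Gamma_2ga_{-t}).
\]
Fix $n\ge\max(64,4N_0)$ so large that
\begin{equation}\label{nlarge}
(32/n)^\kappa<c_1e^{-2}/4.
\end{equation}

Sample $s_0,\dots,s_n\in S$ independently according to $\nu$, and let $b_i\in\SL(\R)$ be a lift of $s_is_0^{-1}$. Almost surely all the $s_i$ are good and $(b_1,\dots,b_n)$ is generic. Indeed, $\nu$ has no atoms, so each $b_i^{60}$ has the same eigenvectors as $b_i$. Given the other points, a failure of (G1) or (G2) then confines $s_j$ to finitely many cosets of stabilizers in $G$ of points of $\mathbb P^1(\mathbb C)$. These cosets are null by assumption. Fix such a sample.

\smallskip\noindent\textbf{Step 3.} We prove a lower bound. Let
\[
Y_t=\{g\in\Omega_0:\Gamma_2ga_{-t}\in K_0\},\qquad\rho(t)=|Y_t|,
\]
and put $e(i,t)=\sum_{k<N_1}\big(e_k(b_i,t)+e_k(b_i^{-1},t)\big)$. There are arbitrarily large $t$ with
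\begin{equation}\label{goodt}
t^{-2}+\frac{8N_1}n\sum_ie(i,t)+16\|\Phi_t-\Phi_t'\|^2+c_1\|\Phi_t\|^2\le\rho(t).
\end{equation}
Indeed, by Lemma \ref{mixing} and \eqref{tight}, the integral of the left side over $[1,T]$ is at most $(0.66+o(1))V(T)$. The integral of the right side is asymptotic to $V(T)$.

For such $t$, at least $n/2$ indices satisfy $N_1e(i,t)\le\rho(t)/4$. After passing to a subsequence of times, these indices form a fixed generic subtuple $\mathbf b$.

Let $w$ be a word of length at most $N_1$ in $\mathbf b$. Apply its letters one at a time and use the invariance of Haar measure. This shows that the set of $g\in Y_t$ with $\Gamma_2wga_{-t}\notin K_{N_1}$ has measure at most $\rho(t)/4$. Hence $\int_{Y_t}\Phi_t'(wg)\,dg\ge\frac34\rho(t)$. By \eqref{goodt} and the Cauchy--Schwarz inequality,
\begin{equation}\label{word}
\int_{Y_t}\Phi_t(wg)\,dg\ge\tfrac12\rho(t).
\end{equation}

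Put $l=\lceil\log t\rceil$. Let $\mu$ be the measure that Proposition \ref{anti} gives for $\mathbf b$ and $2l$, so that
\begin{equation}\label{spread}
\mu^{*2l}\big(B(g,e^{-(2l)^C})\big)\le(32/n)^l\qquad\text{for all }g\in G.
\end{equation}
The operator $\mathcal L\Phi(g)=\int\Phi(wg)\,d\mu(w)$ is a self-adjoint contraction of $L^2(G)$. By \eqref{word} and \eqref{goodt},
\[
\|\mathcal L\Phi_t\|^2\ge\tfrac14\rho(t)\ge\tfrac14\max\big(c_1\|\Phi_t\|^2,\ t^{-2}\big).
\]
The spectral theorem and Jensen's inequality now give
\begin{equation}\label{lower}
\langle\mathcal L^{2l}\Phi_t,\Phi_t\rangle\ge(c_1/4)^l\|\Phi_t\|^2\ge\tfrac14\,(c_1e^{-2}/4)^l.
\end{equation}

\smallskip\noindent\textbf{Step 4.} We prove an upper bound. Replacing $g$ by $gu_r$ and averaging over $r\in[0,1]$, we obtain
\[
\langle\mathcal L^{2l}\Phi_t,\Phi_t\rangle\ll\sup_g\int_0^1\Big|\int\psi(wgu_r)\,f(\Gamma_2wgu_ra_{-t})\,d\mu^{*2l}(w)\Big|\,dr,
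\]
where $g$ ranges over a fixed compact set. We have
\[
\psi(wgu_r)=\psi(wg)+\int_0^r(E\psi)(wgu_{r'})\,dr'.
\]
So it suffices to bound the same integral with $\psi(wgu_r)$ replaced by a bounded weight that does not depend on $r$ and vanishes unless $wg$ lies in a fixed compact set.

Let $\theta$ be the image of the weighted measure $\mu^{*2l}$ under $w\mapsto\Gamma_2wg$. It is supported in a fixed compact set. Put $N=(n/32)^l$, which is at most a fixed power of $t$. For large $t$, the radius $N^5e^{-t}$ is much smaller than $e^{-(2l)^C}$. By \eqref{spread}, a fixed multiple of $\theta$ therefore satisfies the hypotheses of Theorem \ref{key}. We conclude that
\[
\langle\mathcal L^{2l}\Phi_t,\Phi_t\rangle\ll(32/n)^{\kappa l},
\]
with a constant independent of $t$. For large $t$ this contradicts \eqref{lower} and \eqref{nlarge}.

So the first alternative of Lemma \ref{dichotomy} holds. Undoing the translation of Corollary \ref{Ainv} completes the proof. \qed

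\section{$U$-factor classification}

The deduction of factors from joinings follows \cite{Ra2} and \cite[\S7]{Pan}.

\begin{proof}[Proof of Corollary \ref{factor}]
Let $p:(X,m)\to(Y,\nu)$ be a factor map, where $Y$ is a standard Borel space and $\nu=p_*m$ is $\sigma$-finite. Write $m=\int m_y\,d\nu(y)$ with probability measures $m_y$. Then $\int m_y\otimes m_y\,d\nu(y)$ is a $U$-joining. Since $m$ is conservative and ergodic, almost all of its ergodic components are $U$-joinings too.

By Theorem \ref{main}, each such component is carried by a set $\{(\Gamma g,\Gamma qgu_\tau):g\in G\}$, where $q$ commensurates $\Gamma$ and
\[
p(\Gamma qgu_\tau)=p(\Gamma g)\qquad\text{for almost every }g.
\]
Let $\Lambda<G\times\R$ be the group of all pairs $(q,\tau)$ with these two properties. It contains $\Gamma\times\{0\}$.

The commensurator of $\Gamma$ is countable. If $(e,\tau)\in\Lambda$ with $\tau\ne0$, the ergodic flow on $Y$ would be periodic and $\nu$ would be finite, which is false. Hence $\Lambda$ is countable.

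For almost every $g$, the measure $m_{p(\Gamma g)}$ is thus carried by $\{\Gamma qgu_\tau:(q,\tau)\in\Lambda\}$, and this set is in bijection with $\Gamma\backslash\Lambda$. Its points have equal mass, because the maps $g\mapsto qgu_\tau$ preserve Haar measure. So $\Gamma$ has finite index in $\Lambda$.

The homomorphism $(q,\tau)\mapsto\tau$ then has finite image and is trivial. Therefore $\Lambda$ is a discrete subgroup $\Gamma_0$ of $G$, and $p$ agrees almost everywhere with the projection to $\Gamma_0\backslash G$, up to an isomorphism.
\end{proof}

\section*{Appendix: surfaces of convergence type}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $\Sigma_1=\Gamma_1\backslash\mathbb H^2$. It has infinite area. Its limit set is the whole circle, because the horocycle flow is ergodic. So $\Gamma_1$ is infinitely generated, and $\Sigma_1$ contains a simple closed geodesic $c$ that is crossed by another closed geodesic $c'$.

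Cut $\Sigma_1$ along $c$ and glue it back with a twist, obtaining $\Sigma_2=\Gamma_2\backslash\mathbb H^2$. The two surfaces are bi-Lipschitz equivalent, so $\Gamma_2$ is also of convergence type. The isometry $\Sigma_1\setminus c\to\Sigma_2\setminus c$ induces a map $\iota$ on unit tangent vectors based off $c$.

Let $X_i'\subset X_i$ be the set of $x$ for which $xa_t$ leaves every compact set as $t\to+\infty$. It is conull and $AU$-invariant. For $x\in X_1'$ put
\[
\Psi(x)=\iota(xa_t)\,a_{-t}\qquad\text{for large }t.
\]
This does not depend on $t$, because the ray eventually avoids $c$. The same construction with $\iota^{-1}$ gives an inverse, so $\Psi$ is a bijection from $X_1'$ to $X_2'$. It preserves Haar measure on the set of rays that avoid $c$ after time $n$, for each $n$, and hence everywhere.

For fixed $r$ and large $t$, the short horocycle arc from $xa_t$ to $xu_ra_t=xa_tu_{e^{-t}r}$ avoids $c$. Hence $\Psi(xu_r)=\Psi(x)u_r$, and $\Psi$ is an isomorphism of horocycle flows.

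The length of the geodesic in the class of $c'$ is a continuous unbounded function of the twist, so it takes uncountably many values. Only countably many lengths occur in a given commensurability class. The groups $\Gamma_2$ therefore fall into uncountably many classes.
\end{proof}

\end{document}
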